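\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bs}{\backslash}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\bss}{\boldsymbol s}
\newcommand{\bh}{\boldsymbol h}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bb}{\boldsymbol b}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Equidistribution of prime points on horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McAdam [J.\ Mod.\ Dyn.\ 15 (2019), 277--327] shows that the points with almost-prime coordinates are dense in horospherical orbits of Diophantine lattices. We prove that, in the space of $d$-dimensional lattices with $d\geq3$, every dense orbit of the $(d-1)$-dimensional horospherical subgroup is equidistributed along the points with prime coordinates. No Diophantine condition is needed. This is the multi-parameter analogue of Margulis' conjecture on the horocycle flow at prime times. The proof combines a bilinear estimate, Fourier analysis on torus bundles, and Selberg's sieve.
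\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq2$ and put $k=d-1$, $G=\SL_d(\R)$, $\Gamma=\SL_d(\Z)$. We identify $\Gamma g\in X=\Gamma\bs G$ with the lattice of row vectors $\Z^dg$, and write $\mu$ for the invariant probability measure on $X$. The horospherical subgroup
$$
U=\left\{u(\bt)=\begin{pmatrix}1_k&0\\ \bt&1\end{pmatrix}:\bt\in\R^k\right\}
$$
acts on vectors by $(v',v_d)u(\bt)=(v'+v_d\bt,v_d)$. We call $v$ \emph{horizontal} if $v_d=0$. Horizontal vectors are fixed by $U$, so a lattice containing a non-zero one cannot have a dense orbit. By the work of Dani \cite{Dan86}, Ratner and Shah \cite{Sha94}, this is the only obstruction.

\begin{theorem}\label{thm:dani}
If $x\in X$ contains no non-zero horizontal vector, then for every bounded continuous $f:X\to\R$,
$$
\lim_{N\to\infty}\frac1{N^k}\int_{[0,N]^k}f(xu(\bt))\,d\bt=\mu(f).
$$
\end{theorem}

For $d=2$, Margulis conjectured that this remains true when $\bt$ runs through the primes; see \cite{Gor07,SU15}. Sarnak and Ubis \cite{SU15} proved that all limit measures along the primes are absolutely continuous, and Streck \cite{Str23} extended this to other lattices. Forni, Kanigowski and Radziwi\l\l\ \cite{FKR24} treat products of two primes.

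The problem for horospherical groups of higher dimension was taken up by McAdam \cite{McA19}. She proves that the points $xu(\bn)$ are dense when the coordinates of $\bn$ have a bounded number of prime factors, provided $x$ satisfies a Diophantine condition or the quotient is compact. For other sparse sets of times see \cite{Ven10,Kat21,And26}. We know of no earlier result that reaches the primes themselves.

To measure how far a lattice is from having horizontal vectors, put
$$
\|v\|_K=\big(|v'|^2+K^2v_d^2\big)^{1/2},\qquad \lambda(x,K)=\min_{0\neq v\in x}\|v\|_K\qquad(K\geq1).
$$
Then $\lambda(x,K)\ll K^{1/d}$, and $\lambda(x,K)\to\infty$ as $K\to\infty$ exactly when $x$ has no non-zero horizontal vector. We solve the problem in every dimension $d\geq3$.

\begin{theorem}\label{thm:main}
Let $d\geq3$, and let $f:X\to\R$ be bounded and continuous. If $x\in X$ contains no non-zero horizontal vector, then
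\begin{equation}\label{eq:main}
\lim_{N\to\infty}\frac1{\pi(N)^k}\sum_{\substack{p_1,\dots,p_k\leq N\\ \text{\rm prime}}}f\big(xu(p_1,\dots,p_k)\big)=\mu(f).
\end{equation}
More generally, for every $\gamma>0$ there is $r=r(f,\gamma)$ such that
\begin{equation}\label{eq:unif}
\bigg|\sum_{\bp\in A_1\times\dots\times A_k}\big(f(xu(\bp))-\mu(f)\big)\bigg|\leq\gamma\,\pi(N)^k
\end{equation}
whenever $\lambda(x,N)\geq r$ and $A_1,\dots,A_k$ are sets of primes up to $N$.
\end{theorem}

For Diophantine lattices we obtain a rate, and the primes play no role. Let $S(f)$ be the largest sup norm of a derivative of $f$ of order at most $l$, taken with respect to a fixed basis of the Lie algebra. Here $l$ is a large constant depending on $d$.

\begin{theorem}\label{thm:eff}
Let $d\geq3$. There is $\eta>0$ such that, for all $x\in X$, all smooth $f$, and all sets $A\subset\{1,\dots,N\}$, $B\subset\{1,\dots,N\}^{k-1}$,
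$$
\sum_{\bn\in A\times B}\big(f(xu(\bn))-\mu(f)\big)\ll N^k\lambda(x,N)^{-\eta}S(f).
$$
\end{theorem}

Take $D_q=\diag(q^{1/d}1_k,q^{-k/d})$ and $x=\Gamma D_q$. Then $\lambda(x,q)=q^{1/d}$ and $xu(\bp)=\Gamma u(\bp/q)D_q$, and we obtain the equidistribution of Hecke points with prime numerators.

\begin{corollary}
Let $d\geq3$. There is $\eta'>0$ such that, for all integers $q\geq2$,
$$
\frac1{\pi(q)^k}\sum_{\substack{p_1,\dots,p_k\leq q\\ \text{\rm prime}}}f\big(\Gamma u(\bp/q)D_q\big)=\mu(f)+O\big(q^{-\eta'}S(f)\big).
$$
\end{corollary}

For $d=2$, Sarnak and Ubis \cite{SU15} prove that these points become dense, assuming the Ramanujan--Selberg conjectures. Our method needs two independent variables and says nothing about $d=2$. It does apply to compact quotients, such as frame bundles of closed hyperbolic $3$-manifolds.

\begin{theorem}\label{thm:cpt}
Let $G'$ be a connected simple Lie group with finite centre, $\Gamma'$ a cocompact lattice, and $u:\R^k\to G'$ an isomorphism onto an abelian horospherical subgroup, with $k\geq2$. Then Theorem \ref{thm:eff} holds on $\Gamma'\bs G'$ with $N$ in place of $\lambda(x,N)$, and with $l$, $\eta$ and the implied constant depending on these data. In particular \eqref{eq:main} holds for every $x$, with a power saving for smooth $f$.
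\end{theorem}

Theorem \ref{thm:eff} implies \eqref{eq:main} only if $\lambda(x,N)$ exceeds a large power of $\log N$. The difficulty in Theorem \ref{thm:main} is that $\lambda(x,N)$ may grow arbitrarily slowly. The orbit then follows a torus bundle over a smaller space of lattices, which we describe in Section \ref{sec:lattices}. In Section \ref{sec:Fourier} we separate the zero Fourier mode on the fibre from the others, as is done for affine lattices in \cite{Str15} and \cite{LM18}. Section \ref{sec:main} reduces Theorem \ref{thm:main} to three propositions. The first is a bilinear estimate with a power saving for the non-zero modes; it uses the shifting argument of Venkatesh \cite{Ven10} twice (Section \ref{sec:p1}). The second treats the zero mode, for which an upper bound sieve suffices (Section \ref{sec:p2}). The third concerns orbits close to a closed horosphere. There we use periodic approximation as in \cite{SU15}, and replace the primes by a denser model in the spirit of Green and Tao \cite{GT06} (Section \ref{sec:p3}).

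\section{Lattices with horizontal vectors}\label{sec:lattices}

Throughout, $C$ and $\delta$ are positive constants that depend only on $d$ and may change from line to line. We write $\E$ for a normalized sum or integral, $e(t)=e^{2\pi it}$, and $(g\phi)(z)=\phi(zg)$. We use freely that $S(\phi\psi)\ll S(\phi)S(\psi)$ and $S(g\phi)\ll\|g\|^CS(\phi)$. The notation $u(\bt)$, $\|v\|_K$, $\lambda$ will also be used in dimensions $j\leq d$.

\begin{lemma}\label{lem:nd}
Let $z$ be a unimodular lattice in $\R^j$, $2\leq j\leq d$. Suppose $1\leq R\leq\lambda(z,K)$ and $R^j\leq K'\leq K$. For $0<\tau\leq1$, the proportion of $\bt\in\R^{j-1}$ with $|\bt|\leq dK$ for which $\lambda(zu(\bt),K')\leq\tau R$ is $O(\tau^\delta)$.
\end{lemma}

\begin{proof}
Put $h(\bt)=R^{-1}u(\bt)\diag(1_{j-1},K')$. The non-divergence theorem \cite[Theorem 5.2]{KM98}, for polynomial maps of bounded degree, says the following. If, for every non-zero sublattice $\Delta\subset z$, the supremum over the ball of the covolume of $\Delta h(\bt)$ is $\gg1$, then $zh(\bt)$ has a non-zero vector of length at most $\tau$ only for a proportion $O(\tau^\delta)$ of $\bt$.

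If $\Delta$ has rank $j$, its covolume is at least $K'R^{-j}\geq1$. If it has rank $m<j$, write the wedge of a basis as $\omega_0+\omega_1\wedge e_j$ with $\omega_0,\omega_1$ horizontal. The horizontal part of its image under $u(\bt)$ is $\omega_0+\omega_1\wedge\bt$. Since $\omega_1$ has degree $m-1<j-1$,
$$
\sup_{|\bt|\leq K}|\omega_0+\omega_1\wedge\bt|\gg|\omega_0|+K|\omega_1|\gg\lambda(z,K)^m\geq R^m,
$$
where we used Minkowski's theorem for the norm $\|\cdot\|_K$.
\end{proof}

On a shorter piece of orbit, nearly horizontal vectors can be made horizontal.

\begin{lemma}\label{lem:pert}
Let $K$ be large, $m\leq k$ and $1\leq Q\leq K^{1/(2k)}$. Suppose that $\lambda(y,K)\geq1$ and that $y\in X$ contains $m$ independent vectors with $\|v\|_{K^3}\leq Q$. Then there is $y'\in X$ with $m$ independent horizontal vectors of length at most $Q$, such that $\lambda(y',K)\geq\frac12\lambda(y,K)$ and
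$$
f(y'u(\bt))=f(yu(\bt))+O\big(K^{-1/2}S(f)\big)\qquad(\bt\in[0,K]^k).
$$
\end{lemma}

\begin{proof}
Write the wedge of the $m$ vectors as $\omega_0+\omega_1\wedge e_d$. Then $|\omega_1|\ll Q^mK^{-3}$, while $|\omega_0|+K|\omega_1|\gg1$ by Minkowski's theorem. Hence $|\omega_0|\gg1$. So the $m$ equations $v_d+v'\cdot\bb=0$ have a solution with $|\bb|\ll Q^mK^{-3}\leq K^{-5/2}$. Let $g$ be the map $(v',v_d)\mapsto(v',v_d+v'\cdot\bb)$ and put $y'=yg$. The claims follow from $K|\bb|=o(1)$ and $u(-\bt)gu(\bt)=1+O(K^2|\bb|)$.
\end{proof}

Fix a small $\epsilon>0$, to be chosen in terms of $d$. Let $K\geq w\geq2$ and $E=w^\epsilon$. We say that $y\in X$ is \emph{$(K,w)$-split} if it has a primitive horizontal sublattice $\Lambda_0$ of rank $i$, $0\leq i\leq k-1$, such that
\begin{itemize}
\item[(i)] the non-zero vectors of $\Lambda_0$ have length at least $1$, and $i$ independent ones have length at most $E$;
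\item[(ii)] $\|v\|_K\geq w$ for all $v\in y\setminus\Lambda_0$.
\end{itemize}
All estimates below are trivial for bounded $w$, so we take $w$ large. Put $j=d-i\geq2$, let $V_0\subset\R^k$ be the span of $\Lambda_0$, and define
$$
L=\left\{(Z,A):=\begin{pmatrix}1_i&0\\ Z&A\end{pmatrix}:Z\in\R^{j\times i},\ A\in\SL_j(\R)\right\},\qquad Y=(\Gamma\cap L)\bs L .
$$
The space $Y$ is a bundle over $Y_0=\SL_j(\Z)\bs\SL_j(\R)$ with fibre $\TT^{j\times i}$. Both carry invariant probability measures.

Choose $\kappa\in\SO(k)\subset G$ so that $\Lambda_0\kappa^{-1}$ spans the first $i$ coordinates. Let $B$ be the matrix of a reduced basis of $\Lambda_0\kappa^{-1}$ with $\det B>0$. Its rows are nearly orthogonal and have lengths between $1$ and $O(E)$. With
$$
\beta=(\det B)^{-1/j}\ll1,\qquad c=\diag(B,\beta1_j)\,\kappa,
$$
we have $\|c\|\ll E^C$ and $y=\Gamma\ell c$ for some $\ell=(Z_0,A_0)\in L$. If $i=0$, we take $c=1$ and $Y=X$. Write $\bt\kappa^{-1}=(\bt^0,\bt^1)\in\R^i\times\R^{j-1}$, so that $|\bt^1|=\dist(\bt,V_0)$. Then
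\begin{equation}\label{eq:ustar}
u_*(\bt):=cu(\bt)c^{-1}=u(\beta\bt^0B^{-1},\bt^1)\in L .
\end{equation}
For functions $\phi$ on $Y$ and $f$ on $X$ we put
$$
\phi[\bt]=\phi(\ell u_*(\bt)),\qquad f^c(z)=f(zc)\quad(z\in Y).
$$
Thus $f(yu(\bt))=f^c[\bt]$ and $S(f^c)\ll E^CS(f)$.

The projection of $y\kappa^{-1}$ to the last $j$ coordinates is $\beta\Z^jA_0$. Modulo $\Lambda_0$, any vector of $y$ has $V_0$-component $O(E)$. So (ii) gives
\begin{equation}\label{eq:base}
\lambda(\Z^jA_0,K)\gg w.
\end{equation}

For $i\geq1$ let $\phi^\flat(A)=\int\phi(Z,A)\,dZ$ be the mean of $\phi$ over the fibre. For $i=0$ we set $\phi^\flat=\int_Y\phi$. In both cases $S(\phi^\flat)\leq S(\phi)$.

\begin{lemma}\label{lem:fibre}
Let $i\geq1$, and let $f$ be the sum of a constant and a function in $\mathrm C_c(X)$. As $\lambda(y,K)\to\infty$, we have $(f^c)^\flat\to\mu(f)$ uniformly on compact subsets of $Y_0$.
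\end{lemma}

\begin{proof}
Write $B=\diag(b_1,\dots,b_i)B_0$ with $B_0$ in a fixed compact subset of $\SL_i(\R)$ and $b_m\gg\lambda(y,K)$. Then
$$
(f^c)^\flat(A)=\int_{\TT^{j\times i}}f\big(\Gamma\,(Z,1_j)\diag(b_1,\dots,b_i,\beta1_j)\,g_0\big)\,dZ,\qquad g_0=\diag(B_0,A)\kappa .
$$
By \cite[Theorem 1.3]{KM12}, the translates of the torus $\{\Gamma(Z,1_j)\}$ by positive diagonal matrices in $G$ equidistribute in $X$ when the first $i$ entries tend to $\infty$ and the last $j$ tend to $0$. This applies here. The convergence is uniform because $g_0$ stays in a compact set.
\end{proof}

\section{Fourier decomposition on $(\Gamma\cap L)\bs L$}\label{sec:Fourier}

We expand a function on $Y$ along the fibres,
$$
\phi(Z,A)=\sum_{M\in\Z^{j\times i}}\widehat\phi_M(A)\,e(\tr{}^{\mathrm t}\!MZ).
$$
As a representation of $\SL_j(\R)$, the space $L^2(Y)$ is therefore the sum of $L^2(Y_0)$ and of the spaces $L^2(\Gamma_M\bs\SL_j(\R))$. Here $M\neq0$ runs through the $\SL_j(\Z)$-orbits and $\Gamma_M$ is the stabilizer. The latter spaces have no invariant vectors. For $j=2$ they are tempered, since $\Gamma_M$ is amenable, and for $j\geq3$ we have property (T). Hence $L^2_0(Y)$ has a spectral gap. The resulting decay of matrix coefficients (see \cite[\S2.4]{KM96}) reads
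\begin{equation}\label{eq:mix}
\langle g\phi,\psi\rangle=\int_Y\phi\int_Y\overline\psi+O\big(\|g\|^{-\delta}S(\phi)S(\psi)\big)\qquad(g\in\SL_j(\R)).
\end{equation}

\begin{lemma}\label{lem:decay}
If $\int_Y\phi=0$ and $\bt^1\neq0$, then
$$
\langle u_*(\bt)\phi,\phi\rangle\ll\big(E|\bt|/|\bt^1|\big)^C\,|\bt^1|^{-\delta}S(\phi)^2 .
$$
\end{lemma}

\begin{proof}
We have $(Z,1)^{-1}u(0,\bt^1)(Z,1)=u(\bt^1Z',\bt^1)$, where $Z'$ consists of the first $j-1$ rows of $Z$. By \eqref{eq:ustar} this equals $u_*(\bt)$ for some $Z\ll E^C|\bt|/|\bt^1|$. Now apply \eqref{eq:mix}.
\end{proof}

The directions in $V_0$ act trivially on the base, but they do move the non-zero modes.

\begin{lemma}\label{lem:spec}
Let $i\geq1$ and $\phi^\flat=0$. Define the measure $\sigma$ on $\R^i$ by
$\langle u(\bss,0)\phi,\phi\rangle=\int e(\bss\cdot\xi)\,d\sigma(\xi)$. Every ball of radius $\rho$ has $\sigma$-measure $O(\rho^{1/2}S(\phi)^2)$.
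\end{lemma}

\begin{proof}
Let $Ae_j$ denote the last column of $A$. Since $(Z,A)u(\bss,0)=(Z+Ae_j\bss,A)$, we have
$$
\sigma(\mathcal B)=\int_{Y_0}\sum_{M\neq0}|\widehat\phi_M(A)|^2\,\mathbf 1\big({}^{\mathrm t}\!MAe_j\in\mathcal B\big)\,dA .
$$
Replace $A$ by $A\varkappa$ and average over $\varkappa\in\SO(j)$. Let $m$ be a non-zero column of $M$. One coordinate of ${}^{\mathrm t}\!MA\varkappa e_j$ is the inner product of the lattice vector ${}^{\mathrm t}mA$ with the uniformly distributed unit vector $\varkappa e_j$. It lies in a given interval of length $2\rho$ with probability $\ll(\rho/\lambda(\Z^jA,1))^{1/2}$. Sobolev's inequality on $\SO(j)$ and Parseval's identity give
$$
\sum_M\sup_\varkappa|\widehat\phi_M(A\varkappa)|^2\ll S(\phi)^2 .
$$
Finally, $\lambda(\Z^jA,1)^{-1/2}$ is integrable on $Y_0$.
\end{proof}

The next lemma is Margulis' thickening argument, in the form used in \cite{KM96,KM12}.

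\begin{lemma}\label{lem:equi}
If $y$ is $(K,w)$-split and $\epsilon$ is small enough, then
$$
\E_{\bt\in[0,K]^k}\,\phi[\bt]=\int_Y\phi+O\big(w^{-\delta}S(\phi)\big),
$$
with $\delta$ independent of $\epsilon$.
\end{lemma}

\begin{proof}
Let $\alpha=w^{1/(2d)}$ and $a=\diag(1_i,\alpha^{-1}1_{j-1},\alpha^{j-1})$. Fix a smooth probability density $\omega$ of compact support on $\R^k$, and put
$$
I(z)=\int\omega(\bss)\,\phi(zu(\bss)a^{-1})\,d\bss .
$$
For bounded $\bss$ we have $au(\bss)a^{-1}=u_*(\bt')$ with $\bt'\ll E^Cw^{1/2}$. Since $K\geq w$, this gives
$$
\E_{\bt}\,\phi[\bt]=\E_{\bt}\,I(\ell u_*(\bt)a)+O\big(E^Cw^{-1/2}S(\phi)\big).
$$

The shortest vector of the base lattice of $z=\ell u_*(\bt)a$ has length $\alpha^{-1}\lambda(\Z^jA_0u(\bt^1),\alpha^j)$. By \eqref{eq:base} and Lemma \ref{lem:nd}, this exceeds $\tau$ outside a proportion $O(\tau^\delta)$ of $\bt$. Consider such a point $z$. It has a representative in $L$ of norm $O(\tau^{-C})$.

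Let $P\subset L$ be the subgroup of matrices with last row $(0,\dots,0,*)$. It is complementary to $U$, and $p\mapsto apa^{-1}$ does not expand it. Thicken $\omega$ by a bump function of width $\tau$ on $P$, and push the result forward to $Y$ by $g\mapsto zg$. We obtain a probability density $\Omega$ with $S(\Omega)\ll\tau^{-C}$ and
$$
I(z)=\langle a^{-1}\phi,\Omega\rangle+O(\tau S(\phi))=\int_Y\phi+O\big((\tau+\tau^{-C}\alpha^{-\delta})S(\phi)\big),
$$
by \eqref{eq:mix}. Take for $\tau$ a small negative power of $w$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

From now on $k\geq2$ and $K$ is an integer. Averages over $\bn=(n_1,\bn')$ run over the integer points of $[0,K)^k$. For a split lattice we have $\sum_m\dist(e_m,V_0)^2=k-i\geq1$. So we may relabel the coordinates to ensure
\begin{equation}\label{eq:e1}
\dist(e_1,V_0)\geq k^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:1}
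There is $\eta\in(0,\frac1{10})$, depending only on $d$, such that the following holds for all small $\epsilon$. Let $y$ be $(K,w)$-split, and let $\psi,\psi_1,\psi_2$ be bounded by $1$.
\begin{itemize}
\item[(a)] If $\int_Y\phi=0$ and $\psi(\bn)$ is periodic in $n_1$ with period $q\leq w^\eta$, then
$$\E_{\bn}\,\psi(\bn)\phi[\bn]\ll w^{-\eta}S(\phi).$$
\item[(b)] If $\phi^\flat=0$, then
$$\E_{\bn}\,\psi_1(n_1)\psi_2(\bn')\phi[\bn]\ll w^{-\eta}S(\phi).$$
\end{itemize}
\end{proposition}

Theorem \ref{thm:eff} is part (b) with $i=0$, $K=N+1$ and $w=\lambda(x,N)$.

We now fix $\epsilon$ so small that, in addition, $S(f^c)\ll w^{\eta/4}S(f)$. Constants may depend on $\epsilon$. We also fix a smooth function $f$ on $X$ which is constant outside a compact set and has $\mu(f)=0$. For weights $\vartheta=(\vartheta_1,\dots,\vartheta_k)$ put
$$
\Sigma(y,K,\vartheta)=\E_{\bn}\,\vartheta_1(n_1)\cdots\vartheta_k(n_k)\,f(yu(\bn)).
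$$

Let $D=w^{\eta/(4k)}$, and let
$$
\nu(n)=\Big(\sum_{m\mid n,\ m\leq D}\lambda_m\Big)^2
$$
be Selberg's weight \cite[Ch.~6]{IK04}. Here $\lambda_1=1$, $|\lambda_m|\leq1$ and $\sum\lambda_m\lambda_{m'}/[m,m']\leq1/\log D$. Thus $\nu\leq D^2$, $\nu=1$ on primes exceeding $D$, and $\nu$ has mean $O(1/\log w)$ on any interval of length $K\geq w$.

We need two classes of weights. In both, $a_1,\dots,a_k$ are arbitrary integers and the implied constants are fixed.
\begin{itemize}
\item $\vartheta$ is \emph{prime of level $K$} if $0\leq\vartheta_m\ll\log K$, and $\vartheta_m(n)=0$ unless $a_m+n$ is a prime exceeding $K^{1/20}$.
\item $\vartheta$ is \emph{$w$-sieved} if $0\leq\vartheta_m(n)\ll(\log w)\,\nu(a_m+n)$.
\end{itemize}
In either case $\vartheta_m$ has mean $O(1)$ on $[0,K)$; for prime weights this is the Brun--Titchmarsh inequality. Prime weights of level $K$ are $w$-sieved if $\log K\ll\log w\leq\log K$.

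\begin{proposition}\label{prop:2}
Let $y$ be $(K,w)$-split and let $\vartheta$ be $w$-sieved. Then $\Sigma(y,K,\vartheta)\to0$ uniformly as $w\to\infty$ and $\lambda(y,K)\to\infty$.
\end{proposition}

\begin{proposition}\label{prop:3}
There is $C_0\geq2k$, depending only on $d$, with the following property. Suppose that the horizontal vectors of $y$ form a lattice of rank $k$ with last successive minimum $Q\geq2$, where $Q^{C_0}\leq K$. Let $Q^{\epsilon^k}\leq w\leq Q$. If $\vartheta$ is prime of level $K$, there is a $w$-sieved $\widetilde\vartheta$ such that
$$
\Sigma(y,K,\vartheta)=\Sigma(y,K,\widetilde\vartheta)+O_f\big(Q^{-1}+K^{-1/5}\big).
$$
\end{proposition}

These are proved in Sections \ref{sec:p1}--\ref{sec:p3}. Assuming them, we deduce Theorem \ref{thm:main}.

Consider any sequence of $x$, $N$ and $A_1,\dots,A_k$ with $\lambda(x,N)\to\infty$, and hence $N\to\infty$. All limits below are taken along this sequence. Let $K_0$ be the least power of $2^{3^k}$ exceeding $N$, and define
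$$
K_{i+1}=K_i^{1/3},\qquad Q_0=N^{\epsilon_0},\qquad w_i=Q_i^{1/\epsilon},\qquad Q_{i+1}=w_i^2\qquad(0\leq i<k).
$$
Here $\epsilon_0>0$ is a constant so small that $Q_k^{C_0}\leq K_k$. We prove the following by downward induction on $i\in\{0,\dots,k\}$.

\medskip
\noindent$(\mathcal S_i)$\quad\emph{If $\lambda(y,K_i)\to\infty$, if $y$ contains $i$ independent horizontal vectors of length at most $Q_i$, and if $\vartheta$ is prime of level $K_i$, then $\Sigma(y,K_i,\vartheta)\to0$.}
\medskip

Let $i=k$. The horizontal sublattice has successive minima $\mu_1\leq\dots\leq\mu_k=Q\leq Q_k$, and $\mu_1\to\infty$. Its covolume is at most $Q^k$, so every non-horizontal $v\in y$ satisfies $\|v\|_{K_k}\geq K_kQ^{-k}\geq Q$. The $k$ intervals $(Q^{\epsilon^{m+1}},Q^{\epsilon^m})$, $0\leq m<k$, are disjoint and do not contain $\mu_k$. So one of them, say $(w^\epsilon,w)$, contains no successive minimum. Let $\Lambda_0$ be the primitive sublattice spanned by the horizontal vectors of length at most $w^\epsilon$. It has rank at most $k-1$, and it shows that $y$ is $(K_k,w)$-split. Since $w\to\infty$, Propositions \ref{prop:3} and \ref{prop:2} give $(\mathcal S_k)$.

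Now let $i<k$, and assume $(\mathcal S_{i+1})$. Let $\Lambda_0$ be the primitive sublattice spanned by the $i$ given vectors. By passing to subsequences, we may treat two cases separately.

Suppose first that $\|v\|_{K_i}\geq w_i$ for all $v\in y\setminus\Lambda_0$. Then $y$ is $(K_i,w_i)$-split. The weights are $w_i$-sieved because $\log K_i\ll\log w_i$. So Proposition \ref{prop:2} applies.

Otherwise $y$ contains $i+1$ independent vectors with $\|v\|_{K_i}\leq w_i$. Divide $[0,K_i)^k$ into cubes of side $K_{i+1}$, and put
$$
R=\min\big(\lambda(y,K_i),K_{i+1}^{1/d}\big)\to\infty .
$$
On each cube, $\lambda(yu(\bt),K_{i+1})$ varies by at most a bounded factor. By Lemma \ref{lem:nd} with $\tau=R^{-1/2}$, all but a proportion $o(1)$ of the cubes have a corner $\bt_0$ with $\lambda(yu(\bt_0),K_{i+1})\gg R^{1/2}$. The restriction of $\vartheta$ to any cube is prime of level $K_{i+1}$, and so has bounded mean. The exceptional cubes therefore contribute $o(1)$.

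For each remaining cube, $yu(\bt_0)$ contains $i+1$ independent vectors with $\|v\|_{K_i}\leq Q_{i+1}$. By Lemma \ref{lem:pert} we may replace $yu(\bt_0)$, at a cost $o(1)$, by a lattice satisfying the hypotheses of $(\mathcal S_{i+1})$. Applying $(\mathcal S_{i+1})$ to the cube with the largest contribution proves $(\mathcal S_i)$.

Finally, apply $(\mathcal S_0)$ with $y=x$, and with $\vartheta_m$ equal to $\log N$ on $A_m\cap(\sqrt N,N]$ and to zero elsewhere. The primes up to $\sqrt N$ are negligible and $\pi(N)\asymp N/\log N$. So we obtain \eqref{eq:unif} for our test functions $f$. In particular, for $A_m$ the set of all primes up to $N$, the normalized measures converge to $\mu$ and no mass escapes. These measures dominate those of arbitrary sets $A_m$, so \eqref{eq:unif} extends to bounded continuous $f$ by approximation. It contains \eqref{eq:main} as a special case. \qed

\section{Proof of Proposition \ref{prop:1}}\label{sec:p1}

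It suffices to prove both parts for averages over $\bt\in[0,K]^k$ and measurable weights, with some exponent depending only on $d$. Indeed, spread the value of a weight at $\bn$ over the cube $\bn+[0,\tau]^k$, and set it to zero elsewhere. This preserves periodicity and product structure. The discrete average is $\tau^{-k}$ times the continuous one, up to an error $O(\tau E^CS(\phi))$. Then take for $\tau$ a small negative power of $w$. We normalize $S(\phi)=1$.

\medskip
\noindent\emph{Proof of} (a). For an integer $H\geq1$ put
$$
\phi_H=\frac1H\sum_{h=1}^Hu_*(hqe_1)\phi .
$$
By the periodicity of $\psi$, replacing $\phi$ by $\phi_H$ changes the average by $O(Hq/K)$. Lemma \ref{lem:decay} and \eqref{eq:e1} give $\int_Y|\phi_H|^2\ll E^CH^{-\delta}$. Hence, by the Cauchy--Schwarz inequality and Lemma \ref{lem:equi},
$$
\big|\E_{\bt}\,\psi(\bt)\phi_H[\bt]\big|^2\leq\E_{\bt}\,|\phi_H|^2[\bt]\ll E^CH^{-\delta}+(EHq)^Cw^{-\delta}.
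$$
Take for $H$ a small power of $w$. We obtain (a) with some exponent $\eta_1>0$, provided $\epsilon$ is small enough.

\medskip
\noindent\emph{Proof of} (b). Note that $\int_Y\phi=0$. Let $\mathcal A$ be the average in question, and let $1\leq H\leq w^{1/2}$. Let $\bh,\bh'$ range over $\{0\}\times[0,H]^{k-1}$, and regard $\psi_2$ as a function on $\R^k$ that does not depend on $t_1$. Translating by $\bh$ gives
$$
\mathcal A=\E_{\bt}\,\psi_1(t_1)\,\E_{\bh}\,\psi_2(\bt+\bh)\phi[\bt+\bh]+O(H/K).
$$
We remove $\psi_1$ by the Cauchy--Schwarz inequality. With $\phi_{\bh,\bh'}=u_*(\bh)\phi\cdot\overline{u_*(\bh')\phi}$,
$$
|\mathcal A|^2\ll\E_{\bh,\bh'}\Big|\E_{\bt}\,\psi_2(\bt+\bh)\overline{\psi_2(\bt+\bh')}\,\phi_{\bh,\bh'}[\bt]\Big|+w^{-1}.
$$
The remaining weight does not depend on $t_1$. So part (a), with $q=1$, applies to $\phi_{\bh,\bh'}-\int_Y\phi_{\bh,\bh'}$. This yields
\begin{equation}\label{eq:cs}
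|\mathcal A|^2\ll\mathcal C(H)+(EH)^Cw^{-\eta_1},\qquad \mathcal C(H)=\E_{\bh,\bh'}\big|\langle u_*(\bh-\bh')\phi,\phi\rangle\big|.
\end{equation}
Choose $H_1=w^{\eta_2}$ with $\eta_2$ small in terms of $\eta_1$, and $\tau=w^{-\eta_3}$ with $\eta_3$ small in terms of $\eta_2$. For $H\leq H_1$ the last term in \eqref{eq:cs} saves a power of $w$. It remains to find such an $H$ for which $\mathcal C(H)$ does too.

\emph{Case 1: $\dist(e_m,V_0)\geq\tau$ for some $m\geq2$.} This is always so when $i=0$. Take $H=H_1$. Outside a proportion $O(\tau)$ of the pairs $(\bh,\bh')$, we have $\dist(\bh-\bh',V_0)\geq\tau^2H$. Lemma \ref{lem:decay} gives
$$
\mathcal C(H)\ll\tau+(E\tau^{-2})^C(\tau^2H)^{-\delta}.
$$
This saves a power of $w$ if $\eta_3$ and $\epsilon$ are small enough.

\emph{Case 2: $\dist(e_m,V_0)<\tau$ for all $m\geq2$.} Then $i=k-1$, and $\bh\mapsto\bh^0$ is a linear isomorphism from $\{0\}\times\R^{k-1}$ to $\R^i$ with bounded distortion. Take $H=\tau^{-1/2}$ and put $\bss(\bh)=\beta\bh^0B^{-1}$. Since $\bh^1\ll\tau^{1/2}$, we may replace $u_*(\bh-\bh')$ by $u(\bss(\bh-\bh'),0)$ at a cost $O(\tau^{1/2})$. With $\sigma$ as in Lemma \ref{lem:spec}, the Cauchy--Schwarz inequality gives
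$$
\mathcal C(H)^2\ll\tau+\iint\big|\E_{\bh}\,e\big(\bss(\bh)\cdot(\xi-\xi')\big)\big|^2\,d\sigma(\xi)\,d\sigma(\xi').
$$
The pairs with $|\xi-\xi'|\leq H^{-1/2}$ contribute $O(H^{-1/4})$, by Lemma \ref{lem:spec}. For all other pairs the average over $\bh$ is $O(E^CH^{-1/2})$. Again we save a power of $w$ when $\epsilon$ is small enough. \qed

\begin{proof}[Proof of Theorem \ref{thm:cpt}]
On $\Gamma'\bs G'$ the decay \eqref{eq:mix} holds for all $g\in G'$, with $\|g\|$ the norm of $\operatorname{Ad}g$ \cite[\S2.4]{KM96}. It gives $\langle u(\bt)\phi,\phi\rangle\ll|\bt|^{-\delta}S(\phi)^2$ for $\phi$ of mean zero. The thickening argument of Lemma \ref{lem:equi} applies at every point, since there is no cusp, and gives that lemma with $w=K$. The proof above now applies with $V_0=0$ and $E=1$; only Case 1 occurs.
\end{proof}

\section{Proof of Proposition \ref{prop:2}}\label{sec:p2}

Put $\phi=f^c$. We have $\vartheta_m\ll D^2\log w$, $D^{2k}=w^{\eta/2}$ and $S(\phi)\ll w^{\eta/4}$. By Proposition \ref{prop:1}(b), the contribution of $\phi-\phi^\flat$ to $\Sigma(y,K,\vartheta)$ is
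$$
\ll w^{-\eta/4}(\log w)^k=o(1).
$$
If $i=0$, then $\phi^\flat=\mu(f)=0$ and we are done.

Let $i\geq1$ and $\gamma>0$. Choose a smooth $\Psi\geq0$ on $Y_0$ which equals $1$ outside a compact set and has $\int\Psi\leq\gamma$. By Lemma \ref{lem:fibre}, once $\lambda(y,K)$ is large we have
$$
|\phi^\flat|\leq\gamma+\|f\|_\infty\Psi .
$$
The constant $\gamma$ contributes $O(\gamma)$, since the weights have bounded mean. For the other term, write $\vartheta'(\bn')=\vartheta_2(n_2)\cdots\vartheta_k(n_k)$. By positivity,
$$
\E_{\bn}\,\vartheta_1(n_1)\vartheta'(\bn')\Psi[\bn]\ll(\log w)\,\E_{\bn}\,\nu(a_1+n_1)\vartheta'(\bn')\Psi[\bn].
$$
Now $\nu(a_1+n_1)$ is a sum of at most $D^2$ functions, each bounded by $1$ and of period at most $D^2\leq w^\eta$. Apply Proposition \ref{prop:1}(a) to each of them, with the function $\Psi-\int\Psi$. The right-hand side is then
$$
\ll\gamma(\log w)\,\E\,\nu(a_1+n_1)\;\E\,\vartheta'(\bn')+O_\gamma\big(w^{-\eta/2}(\log w)^k\big)\ll\gamma+o(1).
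$$
The constant in front of $\gamma$ does not depend on $\gamma$, so the proposition follows. \qed

\section{Proof of Proposition \ref{prop:3}}\label{sec:p3}

The primes have density $1/\log K$, and we can only afford to lose powers of $\log Q$. The following lemma shows that a trigonometric polynomial with $M$ terms detects at most a factor $\log M$ of this sparsity. It is close to Ramar\'e's large sieve inequality for primes \cite{Ram24}. We give a direct proof.

\begin{lemma}\label{lem:sieve}
Let $I$ be an interval of $K$ integers. Let $0\leq\vartheta\ll\log K$ be supported on primes exceeding $K^{1/20}$. Suppose that $\Psi(n)=\sum_{\theta\in\Theta}c_\theta e(\theta n)$ is non-negative on $\Z$, where $1\leq\#\Theta\leq M$. Then
$$
\E_{n\in I}\,\vartheta(n)\Psi(n)\ll\log(2M)\,\E_{n\in I}\,\Psi(n)+K^{-1/2}\sum_\theta|c_\theta| .
$$
\end{lemma}

\begin{proof}
Put $R=K^{1/20}$. For each $\theta\in\Theta$ there is at most one fraction modulo $1$ with denominator at most $R^2$ and at distance less than $\frac12R^{-4}$ from $\theta$. If there is one, and its reduced denominator exceeds $1$, choose a prime factor of that denominator. Let $\mathcal R$ be the set of chosen primes, so that $\#\mathcal R\leq M$.

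Let $\nu'(n)=(\sum_{m\mid n}\lambda'_m)^2$ be Selberg's weight supported on squarefree $m\leq R$ with no prime factor in $\mathcal R$. We have $\lambda'_1=1$, $|\lambda'_m|\leq1$ and $\sum\lambda'_m\lambda'_{m'}/[m,m']=1/\mathcal G$, where
$$
\mathcal G=\sum_{\substack{m\leq R\ \text{squarefree}\\ p\nmid m\ \forall p\in\mathcal R}}\frac1{\varphi(m)}\geq\log R\prod_{p\in\mathcal R}\Big(1-\frac1p\Big)\gg\frac{\log K}{\log(2M)} .
$$

Let $q=[m,m']$ be a modulus occurring in $\nu'$. It is at most $R^2$ and has no prime factor in $\mathcal R$. By construction, every $\theta\in\Theta$ is at distance at least $\frac12R^{-4}$ from every $b/q\not\equiv0\bmod1$. Expanding $\mathbf 1_{q\mid n}=q^{-1}\sum_be(-bn/q)$ and summing geometric series, we get
$$
\E_{n\in I}\,\mathbf 1_{q\mid n}\Psi(n)=\frac1q\,\E_{n\in I}\,\Psi(n)+O\Big(\frac{R^4}K\sum_\theta|c_\theta|\Big).
$$
Sum this over the at most $R^2$ pairs $m,m'$, and use $\vartheta\ll(\log K)\nu'$.
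\end{proof}

Let $\Lambda_1$ be the horizontal sublattice of $y$ and let $v$ generate $y/\Lambda_1$. Then $|v_d|^{-1}$ is the covolume of $\Lambda_1$, which is at most $Q^k$. The function $\bt\mapsto f(yu(\bt))$ is periodic with respect to $v_d^{-1}\Lambda_1$, and this lattice has a basis of length $O(Q^{k+1})$. We use that basis to identify the quotient with $\TT^k$.

We replace the weights one at a time. Fix an index $m$, and let $\theta\in\TT^k$ be the image of $e_m$. When the other coordinates of $\bn$ are fixed, $f(yu(\bn))=\Phi(n_m\theta)$, where $\Phi$ is bounded on $\TT^k$ and has Lipschitz constant $O(Q^{k+1})$.

Let $\mathcal K\geq0$ be the product Fej\'er kernel on $\TT^k$ of degree $J=\lceil Q^{2k+4}\rceil$. It satisfies
\begin{equation}\label{eq:fejer}
\int\mathcal K=1,\qquad\int\mathcal K(\omega'-\omega)\,|\Phi(\omega')-\Phi(\omega)|\,d\omega\ll Q^{k+1}J^{-1/2}\leq Q^{-1}.
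\end{equation}
Write $\nu_m(n)=\nu(a_m+n)$ and, with averages over $0\leq n<K$, put
$$
a(\omega)=\E_n\,\vartheta_m(n)\mathcal K(n\theta-\omega),\qquad b(\omega)=\E_n\,\nu_m(n)\mathcal K(n\theta-\omega).
$$
We have $\nu_m=1$ on the support of $\vartheta_m$. The function $\nu_m(n)\mathcal K(n\theta-\omega)$ is a non-negative trigonometric polynomial in $n$. Both its number of terms and the sum of the moduli of its coefficients are at most $D^4(2J+1)^k\leq Q^C$. If $C_0$ is large enough, this is at most $K^{1/4}$. Since $\log Q\ll\log w$, Lemma \ref{lem:sieve} gives
$$
g(\omega):=\frac{a(\omega)}{b(\omega)+K^{-1/4}}\ll\log w .
$$
Define
$$
\widetilde\vartheta_m(n)=\nu_m(n)\int g(\omega)\,\mathcal K(n\theta-\omega)\,d\omega .
$$
Then $0\leq\widetilde\vartheta_m\ll(\log w)\nu_m$, and $\widetilde\vartheta_m$ does not depend on the other coordinates. Both $\vartheta_m$ and $(\log w)\nu_m$ have bounded mean. Hence \eqref{eq:fejer} gives
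$$
\E_n\,\vartheta_m(n)\Phi(n\theta)=\int a\,\Phi+O(Q^{-1}),\qquad
\E_n\,\widetilde\vartheta_m(n)\Phi(n\theta)=\int g\,b\,\Phi+O(Q^{-1}).
$$
Moreover $a-gb=K^{-1/4}g\ll K^{-1/5}$. The other weights, whether already replaced or not, have bounded mean. So replacing $\vartheta_m$ by $\widetilde\vartheta_m$ changes $\Sigma$ by $O(Q^{-1}+K^{-1/5})$. Doing this for $m=1,\dots,k$ completes the proof. \qed

\end{document}
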